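# THE LENGTHS OF LOWER CENTRAL SERIES OF 3-MANIFOLD GROUPS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We determine the ordinals at which the transfinite lower central series of a compact 3-manifold group can stabilize. They are exactly the nonzero ordinals up to and including the Church–Kleene ordinal, and each of them occurs for a hyperbolic rational homology sphere.

## 1. INTRODUCTION

Geometrization has made the fundamental groups of 3-manifolds one of the best understood classes of infinite groups. They are residually finite, and their word, conjugacy and membership problems can be solved. One therefore expects invariants of these groups to take far fewer values than they do on finitely presented groups in general.

For the lower central series, this expectation is confirmed by a theorem of Teichner [26]. If the series of a closed orientable 3-manifold group stops after finitely many steps, then the last quotient is itself a 3-manifold group and belongs to a short list. Usually, however, the series does not stop, and it can be continued through the ordinals:

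$$G_1:=G,\qquad G_{\alpha+1}:=[G,G_\alpha],\qquad G_\lambda:=\bigcap_{\alpha<\lambda}G_\alpha\quad\text{for limit ordinals }\lambda.$$

The *length* $\ell(G)$ is the least $\alpha$ with $G_\alpha=G_{\alpha+1}$. The study of the transfinite terms in low-dimensional topology was proposed by Milnor [21], and the length of 3-manifold groups is the subject of a problem of Cochran and Freedman [17, Problem 3.78].

Cochran and Orr [9] related the length to link concordance and 4-dimensional surgery. They found closed hyperbolic 3-manifolds of length at least $\omega+\omega$, which is the largest lower bound we know of in the literature. Mikhailov [19] reached $\omega^2$ with a one-relator group. In the other direction, Ionin, Ivanov, Kuzminskiy and Mikhailov [15] recently proved that a finitely generated group with the nilpotent quotients of a free group has length at most $\omega$. We find all the lengths that occur.

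**Theorem 1.** *For an ordinal $\alpha\geq1$ the following statements are equivalent:*

(1) $\alpha\leq\omega_1^{CK}$.

(2) *$\alpha$ is the length of the fundamental group of a hyperbolic rational homology 3-sphere.*

(3) *$\alpha$ is the length of the fundamental group of a compact 3-manifold.*

(4) *$\alpha$ is the length of a finitely presented group.*

Here $\omega_1^{CK}$ is the *Church–Kleene ordinal*, the least ordinal that is not the order type of a recursive well-ordering. It is much larger than $\omega^\omega$ or $\varepsilon_0$. Clearly (2) implies (3) and (3) implies (4). That (4) implies (1) follows from a classical theorem of Spector, see Lemma 3. The work lies in proving that (1) implies (2).

Thus the transfinite part of the series behaves quite differently from the finite part: its length is as arbitrary for hyperbolic 3-manifolds as for finitely presented groups. The case $\alpha=\omega_1^{CK}$ also has a consequence for decision problems. By Lemma 3, there is a closed hyperbolic 3-manifold group in which the set of words lying in all terms of the series is not hyperarithmetical. In particular, no finite iteration of the halting problem decides it.

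By Stallings' theorem [25], the quotients $G/G_k$ with $k$ finite are invariants of homology cobordism. Cochran and Freedman asked whether the length is invariant too, and Cha and Orr [7] found homology cobordant manifolds of lengths $\omega$ and greater than $\omega$. In fact, a single homology cobordism class exhibits almost all lengths.

**Theorem 2.** *There is a rational homology 3-sphere $Y$ with $\ell(\pi_1Y)=\omega$ such that, for every $\alpha$ with $\omega+\omega\leq\alpha\leq\omega_1^{CK}$, some hyperbolic 3-manifold $M$ smoothly homology cobordant to $Y$ has $\ell(\pi_1M)=\alpha$.*

These theorems concern the fundamental group itself. They do not determine the lengths of its homology localization, which underlies the transfinite Milnor invariants of [8].

Several earlier ideas enter the proof. Mikhailov and Orr [20] studied transfinite lower central series by means of fibre products over a perfect group, the third homology of that group, and central extensions. Bridson [3] used fibre products to realize recursively presented abelian groups as Schur multipliers. Modules with long transfinite filtrations are used by Ionin and Mikhailov [16] to bound lengths of localizations of solvable groups from below.

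Our main difficulty is that Poincaré duality leaves no room for extra relations. A rational homology sphere has $H_2=0$, so every relation must be accounted for. We do this by economizing on generators of a relation module with the help of torsion of coprime orders, in the spirit of Bridson and Tweedale [4].

Section 2 collects general facts about lengths. Section 3 states three Propositions and deduces Theorem 1 from them. Section 4 proves the Propositions and then Theorem 2.

## 2. SOME TRANSFINITE GROUP THEORY

Homology has integer coefficients unless indicated, and manifolds are connected. For a prime $q$, *residually $q$* means residually a finite $q$-group.

**Lemma 1.** *Suppose that an epimorphism $G\to\Gamma$ induces an isomorphism on $H_1$ and that $H_2(\Gamma)=0$. Then $G/G_\alpha\cong\Gamma/\Gamma_\alpha$ for all $\alpha$, and $\ell(G)=\ell(\Gamma)$.*

*Proof.* By the 5-term exact sequence, the kernel $K$ satisfies $K=[G,K]$. Transfinite induction shows that $K\subset G_\alpha$ and that $G_\alpha$ is the preimage of $\Gamma_\alpha$. □

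The next lemma reduces our problem to group theory. The handle construction is standard, compare [7, §2].

**Lemma 2.** *Let $Y$ be a closed oriented 3-manifold and $\Gamma$ a finitely generated group with $H_2(\Gamma)=0$. Suppose that $\phi:\pi_1Y\to\Gamma$ induces an isomorphism on $H_1$. Then $Y$ is smoothly homology cobordant to a hyperbolic 3-manifold $M$ with $\ell(\pi_1M)=\ell(\Gamma)$.*

*Proof.* Choose generators $g_1,\dots,g_s$ of $\Gamma$. Write $g_j=\phi(y_j)w_j$, where $y_j\in\pi_1Y$ and $w_j$ is a product of commutators of words in the $g_i$. Attach 1-handles $g_1,\dots,g_s$ to $Y\times[0,1]$, and then 2-handles along curves representing $g_j^{-1}y_jw_j$. The result is a homology cobordism $X$ from $Y$ to a manifold $M'$, with an epimorphism $\pi_1X\to\Gamma$. Since $X$ is built on $M'$ from 2- and 3-handles, $\pi_1M'\to\pi_1X$ is onto.

By a theorem of Ruberman [23], $M'$ is invertibly homology cobordant to a hyperbolic manifold $M$. This means that $M$ splits $M'\times[0,1]$ into two homology cobordisms. The projection $M\to M'$ is a homology isomorphism, so it has degree $\pm1$ and is onto on $\pi_1$. Now apply Lemma 1 to $\pi_1M\to\Gamma$. □

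**Lemma 3.** *A finitely presented group $G$ has $\ell(G)\leq\omega_1^{CK}$. If equality holds, then the set of words representing elements of $G_{\ell(G)}$ is not hyperarithmetical.*

*Proof.* For a set $X$ of words, let $\Phi(X)$ consist of the words that are equal in $G$ to a product of commutators $[g,x]^{\pm1}$ with $x\in X$. This condition is arithmetical and positive in $X$. The lower central series arises by iterating $\Phi$, starting from the set of all words. Hence the complements of its terms are the stages of a positive arithmetical inductive definition.

Such a definition closes at or before $\omega_1^{CK}$ [24]. It closes before $\omega_1^{CK}$ if its fixed point is hyperarithmetical [22, §2B]. □

For an abelian 2-group $A$, put $2^0A:=A$ and $2^{\beta+1}A:=2(2^\beta A)$, and take intersections at limits. Let $\lambda(A)$ be the least $\beta$ with $2^\beta A=2^{\beta+1}A$. A presentation of an abelian group is *untangled* if its relators are linearly independent. The following construction is well known.

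**Lemma 4.** *For every $\lambda\leq\omega_1^{CK}$ there is an abelian 2-group $A$ with an untangled recursive presentation and $\lambda(A)=\lambda$.*

*Proof.* Choose a recursive linear order whose largest well-ordered initial segment has type $\lambda$. For $\lambda=\omega_1^{CK}$ such an order was constructed by Harrison [13]. Take a generator $e_\sigma$ for each nonempty finite strictly descending sequence $\sigma$. Impose the relations $2e_\sigma=e_{\sigma'}$, where $\sigma'$ is $\sigma$ without its last entry and $e_\emptyset=0$. The relation matrix is triangular with diagonal entries 2. So the presentation is untangled, and every element is uniquely a sum of distinct generators.

For $\beta\leq\lambda$, let $A(\beta)$ be generated by those $e_\sigma$ whose last entry is not among the first $\beta$ elements of the order. It consists of the sums of distinct generators of this kind. These subgroups therefore decrease strictly, and at limits they are the intersections of the earlier ones. The relations give $2A(\beta)=A(\beta+1)$ for $\beta<\lambda$, and $2A(\lambda)=A(\lambda)$. □

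Now let $C$ be a group with augmentation ideal $I=I(C)$. For a $C$-module $V$ put $I^0V:=V$ and $I^{\beta+1}V:=I\cdot I^\beta V$, again with intersections at limits. Let $\ell(V)$ be the least $\beta$ with $I^\beta V=I^{\beta+1}V$. The length of a direct sum is the supremum of the lengths of the summands. For an abelian group $U$ we write $U[C]:=U\otimes\mathbb Z[C]$.

**Lemma 5.** *Let $C$ be finitely generated with $H_1(C)$ finite. Let $q$ be a prime and $Z$ the $q$-primary part of $H_1(C)$.*

(i) *If $Z=0$ and $U$ is a nonzero $q$-group, then $\ell(U[C])=1$.*

(ii) *If $Z\cong\mathbb Z/2$ and $U$ is a nonzero 2-group, then $\ell(U[C])=1+\lambda(U)$.*

(iii) *If $Z\cong U\cong\mathbb Z/3$, then $\ell(U[C])=3$.*

(iv) *If $C$ is residually $q$ and $U$ is $\mathbb Z$ or $\mathbb Z/q^j$, then $\ell(U[C])\leq\omega$.*

*Proof.* In the first three cases let $C'$ be the kernel of $C\to Z$. A finite $q$-group with cyclic abelianization is cyclic, so $H_1(C';\mathbb Z/q)=0$. As a $C'$-module, the kernel $V$ of $U[C]\to U[Z]$ is a sum of copies of $U\otimes I(C')$. The coinvariants of each copy are $U\otimes H_1(C')=0$. Thus $V=IV$, so $V$ lies in every $I^\beta U[C]$, and $\ell(U[C])=\ell(U[Z])$.

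This gives (i) and (iii). In (ii), $I\cdot U[Z]$ is a copy of $U$ on which the generator of $Z$ acts by $-1$. Hence $I^{1+\beta}U[Z]$ is the subgroup $2^\beta U$ of this copy.

In (iv), $U[C]$ embeds in a product of modules $(\mathbb Z/q^i)[Q]$, with $Q$ a finite $q$-quotient of $C$. Each of these is annihilated by a power of $I$. □

Finally, we need a special case of a theorem of Baumslag, Dyer and Miller [2].

**Theorem 3.** *If an abelian group $A$ has an untangled recursive presentation, then there is a finitely presented group $W$ with $H_1(W)=H_2(W)=0$ and $H_3(W)\cong A$.*

## 3. OUTLINE OF THE PROOF OF THEOREM 1

Let $\Pi$ be a set of primes. We call a group $N$ *$\Pi$-balanced on $k$ generators* if $N=F/R$, with $F$ free of rank $k\geq1$, and there are $r_1,\dots,r_k\in R$ such that

- their classes form a basis of $H_1(F)$, and
- the quotient of the relation module $H_1(R)$ by the $N$-submodule they generate is $\Pi$-torsion.

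A perfect group with a presentation having equally many generators and relators is $\Pi$-balanced for every $\Pi$. The first proposition places the third homology of $N$ in the $\omega$-th term of a lower central series.

**Proposition 1.** *Let $\Pi^+$ and $\Pi^-$ be disjoint sets of primes and let $q^\pm\in\Pi^\pm$. Suppose that*

- *$N$ is finitely presented, has $H_2(N)=0$, and is both $\Pi^+$- and $\Pi^-$-balanced on $k$ generators;*
- *$C$ is finitely presented, has $H_1(C)$ finite and $H_2(C)=0$, and is both residually $q^+$ and residually $q^-$.*

*Let $S^\pm$ be the free product of $2k$ copies of $\mathbb Z/q^\pm$. Then there is a finitely generated group $\Gamma$ with $H_2(\Gamma)=0$, and a homomorphism $C*S^+*S^-\to\Gamma$ inducing an isomorphism on $H_1$, such that*

$$\Gamma_\omega\cong H_3(N)[C]\qquad\text{and}\qquad\ell(\Gamma)=\omega+\ell\big(H_3(N)[C]\big).$$

*If $N=1$, the homomorphism can be taken to be onto.*

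If $C$ is the group of a closed oriented 3-manifold, then $C*S^+*S^-$ is the group of its connected sum with $4k$ lens spaces. Lemma 2 then gives a hyperbolic rational homology sphere $M$ with

$$\ell(\pi_1M)=\omega+\ell\big(H_3(N)[C]\big).\tag{$*$}$$

As a first example, take $C=1$ and let $N$ be the binary icosahedral group. Then $\Gamma_\omega\cong\mathbb Z/120$ is central and the length is $\omega+1$. In view of Lemma 5(ii), we would like to take $C=\mathbb Z/2$ instead and to put the groups of Lemma 4 into $H_3(N)$. But $\mathbb Z/2$ is not residually $q$ for two primes, and the groups of Theorem 3 need not be balanced. The other two propositions remove these obstacles.

**Proposition 2.** *There are hyperbolic rational homology 3-spheres with fundamental groups $C(11)$ and $C(34)$ such that*

(i) *$|H_1(C(11))|=2\cdot(23\cdot43)^2$, and $C(11)$ is residually 23 and residually 43;*

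(ii) *$|H_1(C(34))|=12\cdot(67\cdot101\cdot443\cdot509)^2$, and $C(34)$ is residually 67 and residually 443.*

**Proposition 3.** *Let $W$ be a finitely presented group on $d$ generators with $H_1(W)=H_2(W)=0$. Then there is a finitely presented group $N$ with $H_2(N)=0$ which is both $\{7\}$- and $\{31\}$-balanced on $d+5$ generators, and*

$$H_3(N)\cong H_3(W)\oplus\mathbb Z/8\oplus U,$$

*where $U$ is finite of order prime to $2$, $23$ and $43$.*

We now show that (1) implies (2) in Theorem 1.

**Case I**: $\alpha$ is finite.

For $\alpha=1$ let $Y=S^3$. For $\alpha\geq2$ let $Y=S^3/Q$, where $Q$ is the generalized quaternion group of order $2^\alpha$ (cyclic if $\alpha=2$). In both cases $\pi_1Y$ has length $\alpha$ and $H_2=0$. Apply Lemma 2 to the identity of $\pi_1Y$.

**Case II**: $\omega+4\leq\alpha\leq\omega_1^{CK}$.

Write $\alpha=\omega+1+\lambda$ with $3\leq\lambda\leq\omega_1^{CK}$. Choose $A$ with $\lambda(A)=\lambda$ by Lemma 4, then $W$ by Theorem 3, and then $N$ by Proposition 3. Proposition 1 applies with

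$$C=C(11),\qquad q^+=23,\quad\Pi^+=\{7,23\},\qquad q^-=43,\quad\Pi^-=\{31,43\}.$$

By Lemma 5, the module $(A\oplus\mathbb Z/8)[C]$ has length $1+\lambda$, and $U[C]$ has length at most 1. So $(*)$ gives the length $\alpha$.

**Case III**: $\omega\leq\alpha\leq\omega+3$.

The simple groups $SL_2(8)$ and $SL_2(16)$ have trivial multiplier, and they have presentations with equally many generators and relators [6]. Their third homology groups are $\mathbb Z/126$ and $\mathbb Z/255$.

This is a standard calculation with Sylow subgroups [5, III.10]. The odd Sylow subgroups of $SL_2(2^f)$ are cyclic and their normalizers act by $\pm1$, which gives the odd part $\mathbb Z/(4^f-1)$. The Sylow 2-subgroup is $\mathbb F_{2^f}$, so the 2-part has exponent at most 2. The mod 2 cohomology consists of the $\mathbb F_{2^f}^\times$-invariant polynomials, and the first of positive degree is the norm, in degree $f$.

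Now $(*)$ and Lemma 5 give the following lengths. Here $\Pi^\pm=\{q^\pm\}$, with the primes $q^\pm$ supplied by Proposition 2.

| $N$ | $C$ | $\ell(\pi_1M)$ |
|---|---|---|
| $1$ | $C(11)$ | $\omega$ |
| $SL_2(16)$ | $C(11)$ | $\omega+1$ |
| $SL_2(8)$ | $C(11)$ | $\omega+2$ |
| $SL_2(16)$ | $C(34)$ | $\omega+3$ |

This completes the deduction of Theorem 1. □

## 4. PROOFS OF THE PROPOSITIONS

We begin by replacing each relator of a balanced group by a product of two torsion elements.

**Lemma 6.** *Let $N=F/R$ be $\Pi$-balanced by means of $r_1,\dots,r_k$, and let $q\in\Pi$. Put*

$$G:=\langle F,\ a_j,\ b_j\mid a_j^q=b_j^q=1,\ r_j=a_jb_j\quad(1\leq j\leq k)\rangle,$$

*and let $G\to N$ be the epimorphism which extends $F\to N$ and kills the $a_j$ and $b_j$. Then*

(i) *the map to $G$ from the free product $S$ of the groups $\langle a_j\rangle$ and $\langle b_j\rangle$ is a homology isomorphism;*

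(ii) *the kernel $K$ of $G\to N$ has $\Pi$-torsion abelianization;*

(iii) *$G$ is residually $q$.*

*Proof.* The group $G$ is a tree product with central vertex group $F$, leaves $D^j:=\langle a_j\rangle*\langle b_j\rangle$ and infinite cyclic edge groups. Since the $r_j$ form a basis of $H_1(F)$, the Mayer–Vietoris sequence gives (i).

The conjugates of the $a_j$ and $b_j$ generate a subgroup of $H_1(K)$ annihilated by $q$. The quotient by this subgroup is $H_1(R)$ modulo the submodule generated by the $r_j$. This gives (ii).

For (iii), recall that free products of residually $q$ groups are residually $q$ [12]. This applies to $F$ and the $D^j$. Note also that each edge group is its own centralizer in both adjacent vertex groups.

Write a given $g\neq1$ in reduced form. The fact that this form is reduced and nontrivial is witnessed by finitely many nontrivial elements of vertex groups, namely syllables and their commutators with generators of edge groups. Choose finite $q$-quotients $\bar D^j$ in which these elements survive. Then choose such a quotient $\bar F$, so large that the order of each $r_j$ is at least the order of $a_jb_j$ in $\bar D^j$.

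Now enlarge the quotient $\bar D^j$ by successive central extensions with kernel $\mathbb Z/q$. Each step multiplies the order of $a_jb_j$ by at most $q$, and this order can be made arbitrarily large. So we can make it equal to the order of $r_j$ in $\bar F$.

Then $g$ survives in a tree product $\bar G$ of finite $q$-groups over cyclic subgroups. Higman [14] proved that an amalgam of two finite $q$-groups over a cyclic subgroup is residually $q$. Applying this one edge at a time, we obtain a map from $\bar G$ to a finite $q$-group that is injective on all vertex groups. Its kernel is free, so $\bar G$ is residually $q$. □

*Proof of Proposition 1.* Let $G^\pm$ and $K^\pm$ be given by Lemma 6 for $\Pi^\pm$ and $q^\pm$. Consider the fibre product

$$P:=(C*G^+)\times_{C*N}(C*G^-).$$

It is finitely generated because $C*N$ is finitely presented. It is infinite, and it is residually nilpotent because $C*G^\pm$ is residually $q^\pm$. We map $C*S^+*S^-$ to $P$ by sending $C$ to the diagonal, $S^+$ to the first factor and $S^-$ to the second.

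For any group $X$, the kernel $\mathcal X$ of $C*X\to C$ is the free product of the $C$-conjugates of $X$. Thus $H_i(\mathcal X)=H_i(X)[C]$ for $i>0$. In this notation

$$P=\mathcal P\rtimes C,\qquad\mathcal P:=\mathcal G^+\times_{\mathcal N}\mathcal G^-.$$

The kernel $L^\pm$ of $\mathcal G^\pm\to\mathcal N$ is generated by conjugates of $K^\pm$. Hence $H_1(L^\pm)$ is $\Pi^\pm$-torsion, and $H_1(L^+)\otimes H_1(L^-)=0$.

**Step 1**: The homology of $\mathcal P$.

The double mapping cylinder of $B\mathcal G^+\leftarrow B\mathcal P\to B\mathcal G^-$ fibres over $B\mathcal N$, with fibre the join of $BL^+$ and $BL^-$. By the Künneth formula this join has no reduced homology in degrees $\leq3$. So the double mapping cylinder has the homology of $\mathcal N$ in these degrees.

We have $H_1(\mathcal N)=H_2(\mathcal N)=0$. By Lemma 6(i), $H_2(\mathcal G^\pm)=0$, and the maps $H_3(\mathcal G^\pm)\to H_3(\mathcal N)$ vanish because $S^\pm$ dies in $N$. The Mayer–Vietoris sequence therefore gives isomorphisms of $C$-modules

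$$H_1(\mathcal P)\cong H_1(S^+*S^-)[C],\qquad H_2(\mathcal P)\cong H_3(N)[C].$$

**Step 2**: The group $\Gamma$.

By Step 1, we can extend the map on $C*S^+*S^-$ to an epimorphism

$$E:=C*S^+*S^-*\Phi\longrightarrow P,$$

where $\Phi$ is a finitely generated free group mapping into $[\mathcal P,\mathcal P]$. Let $\mathcal R$ be its kernel and $\mathcal E$ the kernel of $E\to C$. As $H_2(\mathcal E)=0$, the 5-term sequence yields an exact sequence of $C$-modules

$$0\to H_2(\mathcal P)\to\mathcal R/[\mathcal E,\mathcal R]\to H_1(\Phi)[C]\to0.$$

The last module is free, so $H_2(\mathcal P)$ has a $C$-invariant complement $\mathcal Q/[\mathcal E,\mathcal R]$. Define

$$\Gamma:=E/\mathcal Q,\qquad\mathcal V:=\mathcal E/\mathcal Q,\qquad Z:=\mathcal R/\mathcal Q.$$

Then $\Gamma=\mathcal V\rtimes C$ is finitely generated, and $\mathcal V$ is a central extension of $\mathcal P$ by $Z$. The transgression $H_2(\mathcal P)\to Z$ is an isomorphism, and so $H_1(\mathcal V)\cong H_1(\mathcal P)$. In particular, $C*S^+*S^-\to\Gamma$ induces an isomorphism on $H_1$.

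**Step 3**: $H_2(\Gamma)=0$.

Ganea's exact sequence [11] reads

$$Z\otimes H_1(\mathcal V)\to H_2(\mathcal V)\to H_2(\mathcal P)\to Z,$$

where the first map sends a commuting pair to its torus class. The last map is injective. So $H_2(\mathcal V)$ is generated by torus classes $z\wedge a$, with $z\in Z$ and $a$ a $C$-conjugate of a generator of $S^+$ or $S^-$. By symmetry we may assume the former, so that $a^{q^+}=1$.

Let $\tilde L\subset\mathcal V$ be the preimage of $1\times L^-$. The map $y\mapsto[a,y]$ is a homomorphism $\tilde L\to Z$. It factors through the $\Pi^-$-torsion group $H_1(L^-)$ and is annihilated by $q^+$, so it is trivial. Thus $a$ centralizes $\tilde L$, and $z\wedge a$ depends only on the class of $z$ in $H_1(\tilde L)$.

By the 5-term sequence, the image of $Z$ in $H_1(\tilde L)$ is the cokernel of $H_2(L^-)\to H_2(\mathcal P)\cong Z$. The spectral sequence of $1\to L^-\to\mathcal P\to\mathcal G^+\to1$, together with $H_2(\mathcal G^+)=0$, shows that this cokernel is a quotient of $H_1(\mathcal G^+;H_1(L^-))$. Hence it is $\Pi^-$-torsion. So $z\wedge a$ is both $\Pi^-$-torsion and annihilated by $q^+$, and it vanishes.

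We have shown that $H_2(\mathcal V)=0$. Also $H_2(C)=0$, and $H_1(C;H_1(\mathcal V))=0$ because $H_1(\mathcal V)$ is induced from the trivial subgroup. Hence $H_2(\Gamma)=0$.

**Step 4**: The lower central series of $\Gamma$.

Since $\Gamma/Z=P$ is residually nilpotent, $\Gamma_\omega\subset Z$. For the converse, note that the nilpotent quotients of $\Gamma$ are finite, because $H_1(\Gamma)$ is finite. So it suffices to show that $Z$ dies in every finite $q$-quotient $Q$ of $\Gamma$.

By symmetry, assume $q\neq q^-$. The kernel $J$ of $\Gamma\to C*G^+$ contains $Z$, and the 5-term sequence gives $J/[\Gamma,J]\cong H_1(S^-)$. The image $\bar J$ of $J$ in $Q$ therefore satisfies $\bar J=[Q,\bar J]$, and so it is trivial. Hence $\Gamma_\omega=Z\cong H_3(N)[C]$.

The series does not stop at a finite stage, since $P$ is infinite and the nilpotent quotients are finite. As $\mathcal V$ centralizes $Z$, we have $\Gamma_{\omega+\beta}=I^\beta Z$ for all $\beta$. This is the formula for $\ell(\Gamma)$.

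If $N=1$, take the $r_j$ to be a basis of $F$. Then $G^\pm=S^\pm$, and $\Gamma=P$ is generated by $C$, $S^+$ and $S^-$. □

*Proof of Proposition 2.* The automorphism

$$\varphi(a)=ab^2,\qquad\varphi(b)=b\,\varphi(a)$$

of the free group $\langle a,b\rangle$ fixes $aba^{-1}b^{-1}$ and has trace 4 on homology. It is the monodromy of a hyperbolic once-punctured torus bundle, whose stable letter $t$ is a slope on the cusp.

For $n\geq7$, let $M(n)$ be the Dehn filling along $t^n$ of the $n$-fold cyclic cover dual to the fibre. Every slope on a maximal cusp has length at least 1, so $t^n$ has length greater than 6 on the lifted cusp. By the 6-theorem [1, 18] and geometrization, $M(n)$ is hyperbolic. Its group $C(n)$ is generated by $a$ and $b$, with the relations $\varphi^n(g)=g$. Hence

$$|H_1(C(n))|=\operatorname{tr}(\varphi_*^n)-2=\prod_{\zeta^n=1}(4-\zeta-\zeta^{-1}).$$

For a primitive $n$-th root of unity $\zeta$, let $\nu_n$ be the norm of $4-\zeta-\zeta^{-1}$ from $\mathbb Q(\zeta+\zeta^{-1})$ to $\mathbb Q$. One computes

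$$\operatorname{tr}(\varphi_*^{11})-2=2\cdot989^2,\qquad\operatorname{tr}(\varphi_*^{17})-2=2\cdot51409^2,\qquad\operatorname{tr}(\varphi_*^{17})+2=6\cdot29681^2.$$

Thus $\nu_{11}=23\cdot43$, $\nu_{17}=101\cdot509$ and $\nu_{34}=67\cdot443$, which gives the stated orders of $H_1$. It remains to show that $C(n)$ is residually $q$ for every odd prime $q$ dividing $\nu_n$.

The automorphism of $C(n)\subset PSL_2(\mathbb C)$ induced by $\varphi$ has order exactly $n$, since $\operatorname{tr}(\varphi_*^i)$ increases strictly with $i\geq0$. It comes from an orientation preserving homeomorphism. By Mostow rigidity it is conjugation by an element $\tau\in PSL_2(\mathbb C)$ of order $n$.

Lift $a,b,\tau$ to $SL_2(\mathbb C)$, choosing the sign of $a$ so that $\tau b\tau^{-1}=b\,\tau a\tau^{-1}$. Let $X,Y,Z,T$ be the traces of $a,b,ab,\tau$. Then $T^2=2+\zeta+\zeta^{-1}$ for a primitive $n$-th root of unity $\zeta$. As $C(n)$ is torsionfree, cocompact and not cyclic, we have $XYZ\neq0$ and $X\neq2$.

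The equation $\tau a\tau^{-1}=-ab^2$ would give $YZ=0$. Therefore

$$\tau a\tau^{-1}=ab^2,\qquad\tau b\tau^{-1}=bab^2.$$

Taking traces gives $YZ=2X$ and $Z=Y(X-1)$, so $Y^2=2X/(X-1)$. From $a^{-1}\tau a=b^2\tau$ we get $\operatorname{tr}(b\tau)=2T/Y$. Since $a=\tau^{-1}b^{-1}\tau b$, the formula for the trace of a commutator gives $X=Y^2-2+T^2(4/Y^2-1)$. Eliminating $Y^2$ and dividing by $X-2$, we obtain

$$X^2+(1-T^2)X+T^2=0.$$

This polynomial in $X$ is irreducible over $\mathbb Q(\zeta+\zeta^{-1})$, because its discriminant $T^4-6T^2+1$ is negative for $\zeta=e^{2\pi i/n}$. Its value at 2 is $4-\zeta-\zeta^{-1}$. So $2-X$ is an algebraic integer of norm $\nu_n$.

We can therefore embed $\bar{\mathbb Q}$ in $\bar{\mathbb Q}_q$ so that $X\equiv2$ modulo the maximal ideal. Then $Y\equiv Z\equiv\pm2$, and after changing the sign of $b$ if necessary we have $X\equiv Y\equiv Z\equiv2$. The irreducible pair $a,b$ is conjugate to

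$$\begin{pmatrix}\xi&1\\0&\xi^{-1}\end{pmatrix},\qquad\begin{pmatrix}\eta&0\\u&\eta^{-1}\end{pmatrix},$$

where $\xi+\xi^{-1}=X$, $\eta+\eta^{-1}=Y$ and $u=Z-\xi\eta-(\xi\eta)^{-1}$. Thus $\xi\equiv\eta\equiv1$ and $u\equiv0$.

Both matrices are integral over a finite extension of $\mathbb Q_q$, with unipotent upper triangular reduction. The matrices with these properties form a pro-$q$ group, which does not contain $-1$. So $C(n)$ embeds in it. □

Proposition 3 requires two lemmas. The first embeds $W$ in a quotient of a free product of cyclic groups, with some control over the relations. Let $w_1,\dots,w_d$ generate $W$ and put $w_{d+1}:=1$. Let $z_0$ have order 31, let $z_1,\dots,z_{d+1}$ have order 7, and put

$$L:=\langle z_0\rangle*\langle z_1\rangle*\dots*\langle z_{d+1}\rangle,\qquad\bar L:=\langle z_0\rangle\times\big(\langle z_1\rangle*\dots*\langle z_{d+1}\rangle\big).$$

The group $\bar L$ acts on $\Omega:=\mathbb Z/7\times\mathbb Z/31$, where $z_0$ translates by $(0,1)$ and the other $z_j$ translate by $(1,0)$. Form $\hat W:=W^\Omega\rtimes\bar L$, and identify $W$ with the factor at $(0,0)$. Define $\psi:L\to\hat W$ by

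$$\psi(z_0):=z_0,\qquad\psi(z_j):=w_jz_jw_j^{-1}\quad(j\geq1).$$

Squaring every $z_j$ defines an automorphism $\theta$ of $L$ and of $\bar L$, with $\theta^{15}=1$. We extend it to $\hat W$ by letting it permute the factors of $W^\Omega$ through multiplication by 2. Then $\psi$ commutes with $\theta$.

**Lemma 7.** *The map $\psi$ is onto. For $p\in\{7,31\}$, the $\mathbb Z[1/p][\hat W]$-module $H_1(\ker\psi)[1/p]$ is generated by finitely many elements of the form $(1-z_j)\tau$, where $z_j\in L$ has order $p$.*

*Proof.* The image of $\psi$ surjects onto $\bar L$ and contains $z_0$ and $z_{d+1}$. For $j\geq1$, the commutator $\psi(z_j)z_0\psi(z_j)^{-1}z_0^{-1}$ lies in $W^\Omega$. It is supported on $\{0,1\}^2$, with entry $w_j$ at $(0,0)$ and at $(1,1)$.

The group generated by these commutators and its translate by $(1,1)$ have supports that meet only in $(1,1)$, where both project onto $W$. Their mutual commutators therefore generate the factor $[W,W]=W$ at $(1,1)$. Translating further, we obtain all of $W^\Omega$. So $\psi$ is onto.

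Let $L(p)$ be the normal closure in $L$ of the $z_j$ of order $p$. It contains the kernel of $L\to\bar L$, and hence $\ker\psi$. Its image $\psi(L(p))$ is an extension of a free product of copies of $\mathbb Z/p$ by the normal subgroup $W^\Omega$, so it has $H_2=0$.

By the 5-term sequence, the $L(p)$-coinvariants of $H_1(\ker\psi)$ embed in $H_1(L(p))$, which has exponent $p$. So $H_1(\ker\psi)[1/p]$ is generated by elements of the stated form. Finitely many suffice because $\hat W$ is finitely presented. □

The second lemma will allow us to add one relation without adding a relator. Let $B=\langle g_1,g_2\mid r_1,r_2\rangle$ be the presentation of the binary icosahedral group given by a genus 2 Heegaard splitting of the Poincaré sphere. Let $b$ be a word representing its involution. For odd $n=2h+1$ put

$$B(n):=\langle g_1,g_2,x\mid r_1,r_2,r_3\rangle,\qquad r_3:=bx^hb^{-1}x^{-h-1}.$$

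Conjugating twice by $b$ gives $x^{h^2}=x^{(h+1)^2}$, that is, $x^n=1$. It follows that $bxb^{-1}=x^{-1}$. So $B(n)$ is the amalgam over $\langle b\rangle$ of $B$ and the dihedral group of order $2n$.

For a prime $p$ dividing $n$, let $f$ generate the Sylow $p$-subgroup of $\langle x\rangle$. Let $\varepsilon\in\mathbb Z[1/p][\langle f\rangle]$ be 1 minus the average of the powers of $f$. It is an idempotent of augmentation zero, and it commutes with $b$.

**Lemma 8.** *There are $\kappa_i,\mu_i\in\mathbb Z[1/p][B(n)]$, $i=1,2,3$, such that $\sum\kappa_i\mu_i=\varepsilon$, and $\sum\kappa_ir_i=0$ in the relation module with $p$ inverted.*

*Proof.* Call a row $\kappa$ an *identity* if $\sum\kappa_ir_i=0$. The 3-cell of the Poincaré sphere gives an identity $\iota=(\iota_1,\iota_2,0)$. By Poincaré duality, $\iota_1$ and $\iota_2$ generate $I(B)$ as a right ideal. So we can choose $\mu_1,\mu_2$ with

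$$\iota_1\mu_1+\iota_2\mu_2=(1-b)\varepsilon.$$

In the ring $\varepsilon\mathbb Z[1/p][\langle x\rangle]$, the element $1-f$ is invertible. Hence so are its divisors $1-x$ and $1-x^{h+1}$. Call their inverses $\eta$ and $y$. The element $\bar\eta:=b\eta b^{-1}$ is the inverse of $1-x^{-1}$, so $\eta+\bar\eta=\varepsilon$. This gives

$$(1+b)\eta(1+b)=(1+b)\varepsilon,\qquad(1+b)\eta+\bar\eta(1-b)=\varepsilon.$$

The Fox derivative $\partial:=\partial r_3/\partial x$ satisfies $\partial\cdot(1-x)=(1-x^{h+1})(b-1)$. Therefore $(1+b)y\,\partial=0$.

Since $B$ embeds in $B(n)$, an element of the relation module with vanishing $x$-derivative is a combination of $r_1$ and $r_2$. So there is an identity $(\sigma_1,\sigma_2,(1+b)y)$. Multiplying it on the left by $(1+b)\eta$, we obtain the identity

$$\iota':=(1+b)\cdot(\eta\sigma_1,\ \eta\sigma_2,\ y).$$

Put $\mu_3:=(1-x^{h+1})\,\eta\,(1-\sigma_1\mu_1-\sigma_2\mu_2)$. Then $\sum\iota'_i\mu_i=(1+b)\eta$. The identity $\kappa:=\iota'+\bar\eta\,\iota$ has the required property. □

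*Proof of Proposition 3.* Choose $m\geq1$ such that $m$ generators suffice in Lemma 7 for both primes. Put $n:=15\cdot(7\cdot31)^m$ and

$$\tilde N:=\langle g_1,g_2,x,u_0,\dots,u_{d+1}\mid r_1,\ r_2,\ r_3,\ xu_jx^{-1}u_j^{-2}\quad(0\leq j\leq d+1)\rangle.$$

Let $F$ be the free group on these $d+5$ generators. The $d+5$ relators form a basis of $H_1(F)$, so $H_1(\tilde N)=H_2(\tilde N)=0$.

Each $u_j$ has order $2^n-1$. The group $\tilde N$ is a tree product of finite groups, namely $B$, the dihedral group, and the groups $\langle u_j\rangle\rtimes\langle x\rangle$ of odd order. Hence $H_3(\tilde N)$ is finite. The inclusion of $\langle b\rangle$ in the dihedral group is a homology isomorphism at the prime 2. So the 2-part of $H_3(\tilde N)$ is that of $H_3(B)$, which is $\mathbb Z/8$.

The orders of 2 modulo 23 and 43 are 11 and 14, and neither divides $n$. So all vertex groups have order prime to 23 and 43, and the same holds for $H_3(\tilde N)$.

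**Step 1**: The group $N$ and its homology.

Since $2^{15}-1=7\cdot31\cdot151$, the $p$-adic valuation for $p\in\{7,31\}$ satisfies

$$\operatorname{val}_p(2^{15e}-1)=1+\operatorname{val}_p(e)\qquad(e\geq1).\tag{$**$}$$

Identify $z_j$ with an element of the same order in $\langle u_j\rangle$. This embeds $L$ in $\tilde N$, and $x$ acts on $L$ by $\theta$. We can now regard $\tilde N$ as a tree product with central vertex group $L\rtimes\langle x\rangle$. The leaves are $B(n)$, attached along $\langle x\rangle$, and the groups $\langle u_j\rangle\rtimes\langle x\rangle$, attached along $\langle z_j\rangle\rtimes\langle x\rangle$.

Let $N$ be the quotient of $\tilde N$ by the normal closure $J$ of $\ker\psi$. It is the same tree product with $L$ replaced by $\hat W$, and it is finitely presented. Let $\bar N$ be the further quotient in which $\hat W$ is replaced by $\bar L$. The edge groups remain embedded in both cases.

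The map $L\to\bar L$ is a homology isomorphism by the Künneth formula. Hence so are $L\rtimes\langle x\rangle\to\bar L\rtimes\langle x\rangle$ and the composite $\tilde N\to N\to\bar N$. By excision,

$$H_i(N)\cong H_i(\tilde N)\oplus\ker\big(H_i(\hat W\rtimes\langle x\rangle)\to H_i(\bar L\rtimes\langle x\rangle)\big).$$

The map $\hat W\rtimes\langle x\rangle\to\bar L\rtimes\langle x\rangle$ splits and has kernel $W^\Omega$. This kernel has $H_1=H_2=0$, and its $H_3$ is a sum of copies of $H_3(W)$ that are permuted transitively. So the second summand above vanishes for $i\leq2$ and equals $H_3(W)$ for $i=3$. This proves the assertions about $H_2(N)$ and $H_3(N)$.

**Step 2**: With $p$ inverted, $H_1(J)$ is a cyclic module.

Fix $p\in\{7,31\}$, and put $\Lambda:=\mathbb Z[1/p][N]$ and $V:=H_1(J)[1/p]$. Then $f:=x^{n/p^m}$ generates the Sylow $p$-subgroup of $\langle x\rangle$. It is a power of $x^{15}$, so it centralizes $L$. By Lemma 7, the $\Lambda$-module $V$ has generators $\tau_1,\dots,\tau_m$ such that

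$$f\tau_c=\tau_c,\qquad\tau_c\in(1-z_{j(c)})V,$$

where $z_{j(c)}$ has order $p$.

We move these generators into different isotypic parts for $\langle f\rangle$. By $(**)$ there is an element $v_c\in\langle u_{j(c)}\rangle$ of order $p^{c+1}$. Put $f_c:=f^{p^{c-1}}$. Again by $(**)$, we have $f_cv_cf_c^{-1}=v_cz$ for a generator $z$ of $\langle z_{j(c)}\rangle$. As $f_c$ commutes with $z$,

$$\sum_{i=0}^{p-1}f_c^{\,i}\,v_c\tau_c=v_c\sum_{i=0}^{p-1}z^i\tau_c=0.$$

So $v_c\tau_c$ is annihilated by the $p^c$-th cyclotomic polynomial in $f$.

Now $\mathbb Z[1/p][\langle f\rangle]$ is the product of the cyclotomic rings $\mathbb Z[1/p,\zeta_{p^c}]$ for $0\leq c\leq m$. Let $\varepsilon_c$ be the corresponding idempotents, so that $\varepsilon=\varepsilon_1+\dots+\varepsilon_m$. The element

$$\bar\rho:=v_1\tau_1+\dots+v_m\tau_m$$

satisfies $\varepsilon_c\bar\rho=v_c\tau_c$ for $c\geq1$. Therefore $\bar\rho$ generates $V$, and $\varepsilon\bar\rho=\bar\rho$.

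**Step 3**: $N$ is $\{p\}$-balanced.

Write $N=F/R$. Then $V$ is the quotient of $H_1(R)[1/p]$ by the submodule generated by the relators of $\tilde N$. Lift $\bar\rho$ to $\rho\in H_1(R)[1/p]$ with $\varepsilon\rho=\rho$. Take $\kappa_i$ and $\mu_i$ from Lemma 8. After multiplying $\rho$ by a power of $p$, we may assume that each $\mu_i\rho$ lies in $H_1(R)$.

For $i=1,2,3$, choose $r_i'\in R$ representing $r_i+\mu_i\rho$. Since $\varepsilon$ has augmentation zero, $r_i'$ and $r_i$ have the same class in $H_1(F)$. Moreover,

$$\sum\kappa_ir_i'=\sum\kappa_ir_i+\varepsilon\rho=\rho.$$

So the $\Lambda$-submodule generated by the $r_i'$ contains $\rho$, and hence also the $r_i$. Together with the relators $xu_jx^{-1}u_j^{-2}$, the $r_i'$ therefore generate $H_1(R)[1/p]$. These $d+5$ elements form a basis of $H_1(F)$, as required. □

*Proof of Theorem 2.* The manifold $Y$ used in Case II depends only on the number of generators of $W$. We first bound this number.

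Let $W=\langle w_1,\dots,w_d\rangle$ be as in Theorem 3. Let $D$ and $D'$ be copies of Higman's group on four generators, which is finitely presented and acyclic [10] and contains a nonabelian free group. Choose $c_1,\dots,c_d\in D$ freely generating a free subgroup, with copies $c_i'\in D'$. The elements $w_ic_i\in W*D$ also freely generate a free subgroup, as one sees by projecting to $D$.

Let $W'$ be the amalgam of $W*D$ and $D'$ along $w_ic_i=c_i'$. It is generated by $D$ and $D'$. The Mayer–Vietoris sequence gives

$$H_1(W')=0,\qquad H_2(W')\cong\mathbb Z^d,\qquad H_3(W')\cong H_3(W).$$

The universal central extension $W''$ of $W'$ is finitely presented, has eight generators, and has $H_1=H_2=0$. The map $H_3(W'')\to H_3(W')$ has finitely generated kernel, by the spectral sequence of the extension. It splits because $W\to W'$ lifts to $W''$. So $H_3(W'')$ is the sum of $H_3(W)$ and a finitely generated group.

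Now let $Y$ be the connected sum of $M(11)$, 26 copies of $L(23,1)$ and 26 copies of $L(43,1)$. Proposition 1 with $N=1$ and $k=13$, together with Lemma 1, shows that $\ell(\pi_1Y)=\omega$.

Given $\alpha=\omega+\lambda$ with $\omega\leq\lambda\leq\omega_1^{CK}$, choose $A$ with $\lambda(A)=\lambda$, and apply Proposition 3 to the corresponding group $W''$. The resulting group $N$ is $\{7\}$- and $\{31\}$-balanced on 13 generators, and $H_3(N)$ is the sum of $A$ and a finitely generated group.

By Lemma 5, the finitely generated summand contributes a module of length at most $\omega$ over $C(11)$, while $A$ contributes a module of length $1+\lambda=\lambda$. Proposition 1 and Lemma 2 now give a hyperbolic manifold $M$, homology cobordant to $Y$, with $\ell(\pi_1M)=\alpha$. □
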